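\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Gm{{\mathbb G}_m}
\def\Ical{{\mathcal I}}
\def\Mcal{{\mathcal M}}
\def\Ocal{{\mathcal O}}
\def\Scal{{\mathcal S}}
\def\Ycal{{\mathcal Y}}
\def\Bsf{{\mathsf B}}
\def\ssm{\smallsetminus}
\def\pH{{}^p\!H}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Motives in semisimple quotients of a group ring]{On the motives that occur in the semisimple quotients of a fundamental group ring}
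\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Beilinson, the quotients of a fundamental group ring by the powers of its augmentation ideal are described by homology groups of pairs. We prove a converse which uses only semisimple quotients. Let $\pi$ be the fundamental group of $\PP^1\ssm\{0,1,\infty\}$ at a tangential base point. Then the cohomology of every pair of varieties over a number field is, as a Nori motive and as a Galois representation, a subquotient of a finite dimensional semisimple quotient of the group ring of $\pi$. So the motivic Galois group already acts faithfully on the pro-reductive quotient of the motivic fundamental group.

We also show that the pro-reductive and the pro-algebraic completion of $\pi$ contain the same Galois representations, which answers a question of Petrov, and that every Nori motive embeds in a twist of the limit motive of a smooth projective family.
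\end{abstract}

\maketitle

\section*{Introduction}
Let $\Ical$ be the augmentation ideal of the fundamental group ring of a space $X$. A theorem of Beilinson, recorded by Deligne and Goncharov (\cite{dg}, Prop.\ 3.4) and made integral and explicit by Looijenga \cite{looijenga}, identifies $\Ical/\Ical^{n+1}$ with a relative homology group of $X^n$. When $X$ is a variety, this makes a motive out of every truncation of the group ring. We are concerned with the opposite question: which motives can be found in a fundamental group ring?

The basic case is $X=\PP^1\ssm\{0,1,\infty\}$ with a tangential base point. For the standard one, Brown \cite{brown} proved that the truncations generate the mixed Tate motives over $\ZZ$. To get more, one must allow other finite dimensional quotients of the group ring, namely the algebras $A(V)$ spanned by the monodromy of a local system $V$ defined over a number field. Petrov (\cite{petrov}, Thm.\ 1.2) showed that the semisimplification of the $\ell$-adic cohomology of any variety over a number field is a subquotient of the dual of some $A(V)$. Independently, Ayoub \cite{ayoub:anabelian} proved that the motivic Galois group acts faithfully on the full motivic fundamental group of $X$.

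Petrov finds his cohomology groups in the radical of $A(V)$, that is, in the failure of the monodromy to be semisimple. He points out that this step has no analogue for the pro-reductive completion and asks which representations occur there (\cite{petrov}, Question 1.9). One might expect few: at an ordinary base point, a motivic local system with semisimple monodromy gives an algebra that is pure of weight zero.

We show that at a tangential base point nothing is lost. \emph{Every mixed motive over a number field is a subquotient of $A(V)$ for some $V$ with semisimple monodromy} (Theorem \ref{thm:main}). This strengthens both results just quoted, and it needs no semisimplification of the motive. Moreover, \emph{the pro-reductive and the pro-algebraic completion contain exactly the same Galois representations}, whether or not these are known to come from geometry (Theorem \ref{thm:equal}). For the latter we use Beilinson's construction with coefficients.

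The proof has two parts. We first turn a mixed motive into a piece of a degeneration of pure ones. This works over any subfield of $\CC$ and shows that \emph{every Nori motive embeds in a twist of the limit motive of a smooth projective family} (Theorem \ref{thm:embedding}). Kato, Nakayama and Usui proved the analogous embedding for abstract mixed Hodge structures and expected a motivic version (\cite{knu}, 1.5); this is such a version for Nori motives. In the second part we carry information from one fiber of a local system to another along paths, and Belyi's theorem places these paths in the group ring of $X$.

Several tools are borrowed. The functor $\omega$ of Section \ref{sect:pencil} is Deligne's fiber functor \cite{katz:mellin}, and the local system in Lemma \ref{lemma:pure} is Katz's middle convolution \cite{katz:rigid}. The use of Belyi maps to produce matrix coefficients and their tensor products follows Petrov.

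\smallskip
Throughout, $k$ is a subfield of $\CC$, a variety is a reduced quasi-projective scheme over a field, and $X=\PP^1\ssm\{0,1,\infty\}$. Operations on sheaves are derived.

\section{The universality theorem}\label{sect:statement}
We treat two settings at once. In the \emph{$\ell$-adic setting}, $k$ is a number field, $\Lambda=\QQ_\ell$, and we use bounded constructible complexes of \'etale $\QQ_\ell$-sheaves on $k$-varieties. In the \emph{motivic setting}, $\Lambda=\QQ$ and we use the bounded derived categories of perverse Nori motives. We write $\Mcal(k)$ for the Tannakian category of $\ell$-adic Galois representations, resp.\ Nori motives, over $k$.

In either setting we have the six operations, the ordinary and the perverse $t$-structure, and a conservative functor to constructible complexes on $Y(\CC)$ which respects all of these (see \cite{im}, \cite{terenzi}, \cite{tubach} for motives). So whether a given morphism is injective, surjective or invertible can be checked topologically. If $Z\subset Y$ is closed and $L$ is a local system on $Y\ssm Z$, then $H^n(Y,Z;L)\in\Mcal(k)$ denotes the geometric cohomology of the extension of $L$ by zero.

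We call a local system or a perverse sheaf \emph{semisimple} if the underlying object on $Y(\CC)$ is so. The decomposition theorem says that, on complex points, the direct image of a semisimple perverse sheaf under a projective morphism is a sum of shifted semisimple perverse sheaves. In this generality it is due to Mochizuki \cite{mochizuki}; the case of geometric origin \cite{bbd} suffices for everything but Theorem \ref{thm:equal}.

By a \emph{tangential base point} $\vec a$ at $a\in\PP^1(k)$ we mean a uniformizer $t$ of the henselian local ring at $a$. It defines a nearby cycle functor $\psi_{\vec a}$. In the $\ell$-adic setting the Galois action is fixed by a compatible system of roots of $t$ (\cite{deligne}, \S 15). In the motivic setting we take Ayoub's functor $i^*j_*(-\otimes t^*\mathscr U)$, where $\mathscr U$ is the union of the direct images of the logarithm algebra under the power maps of $\Gm$ (\cite{ayoub:six}, \cite{ayoub:betti}). It realizes to the topological nearby cycles, commutes with proper direct images, and receives a specialization map.

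For a local system $V$ on a dense open $U\subset\PP^1$ we put $V_{\vec a}=\psi_{\vec a}V\in\Mcal(k)$. This is an exact tensor functor, and $V_{\vec a}=V_a$ when $a\in U$. Let $\beta:\PP^1\to\PP^1$ be finite with ramification index $e$ at $a$, and let $v$ be a tangential base point at $\beta(a)$. After a finite extension of $k$, the $e$th roots of $\beta^*v$ are tangential base points at $a$, said to lie over $v$. The fiber $(\beta_*V)_v$ is the direct sum of the fibers of $V$ at all tangential base points over $v$.

We write
\[
A_{\vec a,\vec b}(V)\subset\Hom(V_{\vec a},V_{\vec b})
\]
for the span of the parallel transports along the paths in $U(\CC)$ from $\vec a$ to $\vec b$. So $A_{\vec a}(V):=A_{\vec a,\vec a}(V)$ is a quotient of the group ring $\Lambda\pi_1(U(\CC),\vec a)$. If $V$ is semisimple, then this algebra is semisimple and equals the commutant of $H^0(U,\End V)$. It is then a subobject of $\End(V_{\vec a})$ in $\Mcal(k)$, and the trace form makes it self-dual.

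\begin{theorem}\label{thm:main}
Let $k$ be a number field and $v$ a tangential base point at $0$ defined over $k$. In either setting, for every pair of $k$-varieties $(Y,Z)$ and all integers $n,m$ there is a semisimple local system $V$ on $X$, defined over $k$, such that $H^n(Y,Z;\Lambda)(m)$ is a subquotient of $A_v(V)$.
\end{theorem}

Every Nori motive is a subquotient of a finite sum of motives $H^n(Y,Z)(m)$. Products with $(\AA^1,\{0,1\})$ and $(\Gm,\{1\})$ let us equalize degrees and twists, and a disjoint union then reduces the sum to a single term. So the theorem applies to every Nori motive. As $V$ runs over the semisimple motivic local systems on $X$, the Zariski closures of their monodromy groups form a pro-reductive group with coordinate ring $\bigcup_V A_v(V)^\vee$. We obtain:

\begin{corollary}\label{cor:faithful}
The motivic Galois group of a number field $k$ acts faithfully on this pro-reductive quotient of the motivic fundamental group of $(X,v)$.
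\end{corollary}

In the $\ell$-adic setting, let $\Ocal^{\rm alg}_v\supset\Ocal^{\rm red}_v$ be the rings of regular functions with finite dimensional Galois span on the pro-algebraic, resp.\ pro-reductive, completion over $\QQ_\ell$ of the geometric \'etale fundamental group of $(X,v)$.

\begin{theorem}\label{thm:equal}
For a finite dimensional $\ell$-adic Galois representation $M$ of a number field $k$, the following properties are equivalent and independent of $v$:
\begin{enumerate}
\item[(i)] $M$ is a subquotient of $\Ocal^{\rm alg}_v$;
\item[(ii)] $M$ is a subquotient of $\Ocal^{\rm red}_v$;
\item[(iii)] $M$ is a subquotient of $A_v(V)$ for a semisimple local system $V$ on $X$ defined over $k$.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:main} in Section \ref{sect:transport} and Theorem \ref{thm:equal} in Section \ref{sect:radical}.

\begin{remark}
The base point must be tangential. A semisimple motivic local system $V$ is topologically isomorphic to its weight graded. Hence for $x\in X(k)$ the algebra $A_x(V)$ embeds in $\prod_i\End(\operatorname{gr}^W_iV_x)$, which is pure of weight zero.
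\end{remark}

\section{The pencil attached to a pair}\label{sect:pencil}
By a \emph{pencil of dimension $n$} we mean the following data: a smooth projective variety $\bar Y$ of pure dimension $n$; a reduced simple normal crossing divisor $D=D_0+D_\infty$ with affine complement $Y^\circ$; and a morphism $u:Y^\circ\to\Gm$ which has a zero along every component of $D_0$ and a pole along every component of $D_\infty$. For a local system $L$ on $Y^\circ$ we abbreviate
\[
H^n(u;L):=H^n(\bar Y\ssm D_\infty,\,D_0\ssm D_\infty;\,L).
\]

\begin{lemma}\label{lemma:pencil}
Let $(Y,Z)$ be a pair and $L$ a local system on $Y\ssm Z$. Then $H^n(Y,Z;L)$ is a subquotient of $H^n(u;h^*L)$ for some pencil of dimension $n$ and some morphism $h:Y^\circ\to Y\ssm Z$.
\end{lemma}
\begin{proof}
By Jouanolou's trick we may assume that $Y$ is affine. The basic lemma of Beilinson and Nori (\cite{nori}; \cite{hms}, \S 2.5) says that for a constructible sheaf on an affine variety of dimension $d$ there is a closed subvariety of smaller dimension relative to which the cohomology is concentrated in degree $d$. If $d>n$, then restriction to this subvariety is injective on $H^n$. So we may assume that $\dim Y\le n$, and also that $Y\ssm Z$ is dense. If $\dim Y<n$, then the group is zero by Artin's vanishing theorem.

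Otherwise choose a regular function $b$ on $Y$ whose zero set has dimension $<n$ and contains $Z$, such that $Y_b=(b\ne0)$ is smooth of pure dimension $n$. Embed $Y$ in $\AA^r$ as a closed subvariety. Let $\bar Y$ be a resolution of the closure of $Y_b$ in $\PP^r$ which is an isomorphism over $Y_b$ and has a simple normal crossing boundary. Let $D_\infty$ be the reduced preimage of the hyperplane at infinity. Then $b$ vanishes along all other boundary components.

A general affine-linear function $\lambda$ on $\AA^r$ has a pole along every component of $D_\infty$. By Bertini's theorem its zero divisor on $\bar Y$ is smooth and transversal to the boundary. So $u=b\lambda^N$ defines a pencil when $N$ is large, with $Y^\circ=Y_{b\lambda}$. The map $\bar Y\ssm D_\infty\to Y$ is proper and is an isomorphism over $Y^\circ$, so that $H^n(u;L)=H^n(Y,Y\ssm Y^\circ;L)$. This maps onto $H^n(Y,Z;L)$, because $Y\ssm Y^\circ$ is affine of dimension $<n$.
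\end{proof}

For a complex $K$ on $S\times\Gm$, let $\Omega(K)$ be the direct image on $S$ of the extension of $K$ by zero to $S\times\AA^1$. In other words, we extend $K$ to $S\times\PP^1$ with $!$ at $0$ and $*$ at $\infty$ and then project. So $\Omega$ commutes with duality up to the inversion of $\Gm$. If $S$ is a point and $K$ is perverse, then Artin's theorem and duality show that $\Omega(K)$ is concentrated in degree zero. We thus have an exact functor $\omega=H^0\Omega$ from perverse sheaves on $\Gm$ to $\Mcal(k)$.

\begin{proposition}\label{prop:omega}
Let $u$ be a pencil of dimension $n$ and $L$ a semisimple local system on $Y^\circ$. Let $F$ be the image of $\pH^n(u_!L)\to\pH^n(u_*L)$. Then $F$ is semisimple and $\omega(F)\cong H^n(u;L)$.

Write $F=F'\oplus F''$, where $F''$ has finite support and $F'$ is the intermediate extension of $E[1]$ for a local system $E$. If $n\ge1$, then a general stalk $E_c$ is a subobject of $H^{n-1}(Y_c;L)$ and every stalk $F''_c$ is a subquotient of $H^{n-2}(Y_c;L)(-1)$. Here $Y_c$ is the set of noncritical points of $u$ in $u^{-1}(c)$.
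\end{proposition}
\begin{proof}
Let $j:Y^\circ\subset\bar Y$ and $\gamma=(j,u):Y^\circ\to\bar Y\times\Gm$. The map $\gamma_!L[n]\to\gamma_*L[n]$ factors through the intermediate extension. So $F$ is a subquotient of a perverse direct image of the latter under the projection to $\Gm$, and hence is semisimple. The decomposition $F=F'\oplus F''$ exists over $k$, since the largest subobject of $F$ with finite support maps isomorphically onto the largest such quotient.
\vskip2mm

\emph{Step 1: $\Omega(\gamma_*L)$ vanishes on $D_0$ and equals $j_*L$ on $\bar Y\ssm D_0$.}

There is a natural map $\Omega(\gamma_*L)\to j_*L$. The cohomology of the stalk of its cone at $y\in\bar Y$ is the direct limit of the groups
\[
H^\bullet(B\cap Y^\circ\cap(|u|<\varepsilon);L),
\]
where $B$ runs over the neighborhoods of $y$ and $\varepsilon\to0$. If $y\notin D_0$, then these sets are eventually empty. If $y\in D_0$, choose analytic coordinates at $y$ in which $D$ is given by $z_1\cdots z_s=0$ and $u=z_1^{m_1}\cdots z_s^{m_s}$ with $m_1>0$, and let $B$ be a polydisk. In the coordinates $\log|z_1|,\dots,\log|z_s|$, both $B\cap Y^\circ$ and its subset $|u|<\varepsilon$ are defined by nonempty convex sets. So the inclusion of that subset is a homotopy equivalence, and $\Omega(\gamma_*L)_y=0$.
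\vskip2mm

\emph{Step 2: Proof that $\omega(F)\cong H^n(u;L)$.}

Apply Step 1 to $(1/u,L^\vee)$ and dualize. We find that $\Omega(\gamma_!L)$ is obtained from $L$ by first extending by zero to $\bar Y\ssm D_\infty$ and then taking the direct image on $\bar Y$. Step 1 describes $\Omega(\gamma_*L)$ by the same two operations in the other order. For a local system, the extensions $!$ and $*$ along distinct components of a normal crossing divisor commute. So both complexes have zero stalks on $D_0$ and zero costalks on $D_\infty$. The cone of $\Omega(\gamma_!L)\to\Omega(\gamma_*L)$ has these two properties and vanishes on $Y^\circ$, hence is zero.

Taking cohomology over the projective variety $\bar Y$ gives
\[
H^n(u;L)\cong\omega\big(\pH^n(u_!L)\big)\xrightarrow{\ \cong\ }\omega\big(\pH^n(u_*L)\big).
\]
Since $\omega$ is exact, this is also $\omega(F)$.
\vskip2mm

\emph{Step 3: The stalks.}

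The assertion about $E_c$ follows from generic base change. The logarithmic form $du/u$ has a nonzero residue along every component of $D$. Its zero set is therefore a projective subvariety of the affine variety $Y^\circ$, and so $u$ has finitely many critical points.

Let $i:\{c\}\subset\Gm$. Then $F''_c\subset H^0i^!\,\pH^n(u_*L)$. As $i^!$ of a perverse sheaf lives in degrees $0$ and $1$, the latter group is a quotient of $H^n i^!u_*L=H^n_{u^{-1}(c)}(Y^\circ;L)$. Cohomology with support in a point lives in degree $2n\ne n$. So omitting the critical points embeds $H^n_{u^{-1}(c)}(Y^\circ;L)$ in the cohomology with support in the smooth divisor $Y_c$, which is $H^{n-2}(Y_c;L)(-1)$.
\end{proof}

\section{The degeneration}\label{sect:degeneration}
Let $F$ be a semisimple perverse sheaf on $\Gm$, lisse outside the finite set $S$. We shall obtain $\omega(F)$ as a piece of a limit. Let $\chi$ be the local system of rank one defined by the square root of
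\[
(1-t/x)(1-tx)
\]
on the part of $\Gm\times\AA^1$ where this function of $(x,t)$ is nonzero. It is trivial on $t=0$. Let $U\subset\Gm$ be the set of $t\ne\pm1$ with $t^{\pm1}\notin S$. For $t\in U$, let $P_t$ be the intermediate extension of $F\otimes\chi_t$ to $\PP^1$. These are the fibers of a complex $P$ on $\PP^1\times U$ for which $P[1]$ is an intermediate extension. The groups $H^0(\PP^1,P_t)$ form a local system $V$ on $U$, which is semisimple by the decomposition theorem.

\begin{proposition}\label{prop:limit}
For every tangential base point $\vec 0$ at $t=0$, the object $\omega(F)$ is a subquotient of $V_{\vec 0}$. The two subobjects which define it are stable under the local monodromy, and this acts trivially on $\omega(F)$.
\end{proposition}
\begin{proof}
Put $\Psi=\psi_{\vec 0}P$. This is a perverse sheaf on $\PP^1$ with $H^0(\PP^1,\Psi)=V_{\vec 0}$. Near $\Gm\times\{0\}$, the complex $P$ is the tensor product of the pullback of $F$ with a local system which extends across $t=0$ and is trivial there. So specialization identifies $\Psi|\Gm$ with $F$, with trivial monodromy. Let $\Psi'$ be the extension by zero of $\Psi|\PP^1\ssm\{0\}$. We have monodromy equivariant maps
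\[
V_{\vec 0}=H^0(\PP^1,\Psi)\longleftarrow H^0(\PP^1,\Psi')\longrightarrow H^0(\AA^1,\Psi')=\omega(F).
\]

The kernel of the left map is a quotient of the stalk $H^{-1}(\Psi)_0$. This stalk is $H^{-1}(\Delta,P_t)$, where $\Delta$ is a small disk centered at $0$ and $t\in\Delta$ is very small. It consists of the sections over $\Delta\ssm\{0,t\}$ of a local system whose monodromy around $x=t$ is $-1$. So it is zero, and the left map is injective.

The cokernel of the right map embeds in $H^1$ of the costalk of $\Psi$ at $\infty$. This is dual to the stalk $H^{-1}$ at $\infty$ of the corresponding complex for the dual of $F$. That stalk vanishes by the same argument, now applied to the point $x=1/t$. So the right map is onto.
\end{proof}

\begin{theorem}\label{thm:embedding}
Let $M$ be a Nori motive over $k\subset\CC$. Then there exist a smooth $k$-variety $\Ycal$, a projective morphism $f:\Ycal\to\AA^1$ and integers $n,m$ such that $M$ embeds in the monodromy invariant part of the limit motive $(R^nf_*\QQ)_{\vec 0}(m)$, where $\vec 0$ is given by the coordinate of $\AA^1$.
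\end{theorem}
\begin{proof}
By Lemma \ref{lemma:pencil} and Proposition \ref{prop:omega}, $M$ is a subquotient of $\omega(F)(m)$, where $F$ comes from a pencil of some dimension $n$ and $L=\QQ$. Let $\Ycal^\circ$ be the \'etale double cover of $\{(y,t)\in Y^\circ\times U: u(y)\ne t^{\pm1}\}$ defined by $\chi$. Choose a smooth variety $\Ycal$ containing it as a dense open subset such that $g^\circ=(u,t)$ extends to a projective morphism $g:\Ycal\to\PP^1\times\AA^1$. Let $f$ be the second component of $g$.

Away from the sections $x=0,t,1/t,\infty$ of $\PP^1\times U$, the perverse sheaf $P[1]$ is a summand of the image of $\pH^{n+1}(g^\circ_!\QQ)\to\pH^{n+1}(g^\circ_*\QQ)$. This map factors through $\pH^{n+1}(g_*\QQ)$. As $P[1]$ is an intermediate extension, it is a subquotient of $\pH^{n+1}(g_*\QQ)$ on all of $\PP^1\times U$. By the decomposition theorem the exact sequences involved split topologically and the perverse Leray spectral sequence degenerates. Hence $V$ is a subquotient of $R^nf_*\QQ$ on a dense open subset of $U$.

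By Proposition \ref{prop:limit}, the motive $H=(R^nf_*\QQ)_{\vec0}(m)$ has monodromy stable submotives $M''\subset M'$ such that $M'/M''\cong M$ has trivial monodromy. After extracting a root of $t$ we may assume that the monodromy of $H$ is unipotent. We now use Chevalley's exterior power argument. If $M''$ has rank $r$, then the exterior product embeds $M\otimes\det M''$ in $\wedge^{r+1}H$, and the image is monodromy invariant. The dual of $\det M''$ has rank one and so is pure. It is therefore a summand of a twist of the cohomology of a smooth projective variety $T$ (\cite{hms}, \S 10.2). By the K\"unneth formula, a smooth projective model over $\AA^1$ of the product of $T$ with the $(r+1)$st fiber power of the family is as desired.
\end{proof}

\begin{corollary}\label{cor:absolute}
Every Nori motive is a subquotient of a twist of the absolute cohomology of a projective variety, and also of that of a smooth affine variety.
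\end{corollary}
\begin{proof}
By the local invariant cycle theorem \cite{bbd}, the cohomology of $Y_0=f^{-1}(0)$ maps onto the invariant part of the limit. This gives the first assertion. Apply it to $M^\vee$, and embed $Y_0$ in $\PP^N\times\{0\}\subset Q:=\PP^N\times\AA^1$. By duality, $M$ is a subquotient of a twist of some $H^i_{Y_0}(Q)$. The map $H^i_{Y_0}(Q)\to H^i(Q)$ is zero, because $H^i(Q)$ restricts isomorphically to $\PP^N\times\{1\}$. So $H^i_{Y_0}(Q)$ is a quotient of $H^{i-1}(Q\ssm Y_0)$. Now use Jouanolou's trick.
\end{proof}

\section{The transport along paths}\label{sect:transport}
From now on $k$ is a number field. Until Lemma \ref{lemma:descent} we allow finite extensions of $k$ without mention, so that points and tangential base points may be defined over any number field.

For a tangential base point $v$ at $0$, let $\Scal_v$ be the class of objects which, after such an extension, are a subquotient of $A_v(V)$ for a semisimple $V$ on $X$. It is closed under subquotients and duals. We call an object \emph{visible} if it lies in $\Scal_v$ for every $v$.

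\begin{lemma}\label{lemma:belyi}
Given a dense open $U\subset\PP^1$, points $a,b\in\PP^1$ and $v$, there exist tangential base points $\vec a,\vec b$ at $a,b$, equal if $a=b$, with the following property. For every semisimple local system $V$ on $U$, the space $A_{\vec a,\vec b}(V)$ is a subobject of $\Hom(V_{\vec a},V_{\vec b})$ and lies in $\Scal_v$.
\end{lemma}
\begin{proof}
By Belyi's theorem \cite{belyi} there is a finite map $\beta:\PP^1\to\PP^1$, unramified over $X$, which sends $a$, $b$ and $\PP^1\ssm U$ into $\{0,1,\infty\}$. After composing it with $27z^2(z-1)^2/4(z^2-z+1)^3$ we may assume that it sends all these points to $0$. Choose $\vec a$ and $\vec b$ over $v$.

The local system $V'=\beta_*(V|\beta^{-1}X)$ is semisimple, and $V_{\vec a}$ and $V_{\vec b}$ are summands of $V'_v$. Consider the resulting morphism $A_v(V')\to\Hom(V_{\vec a},V_{\vec b})$. It sends a loop to the transport along its lift at $\vec a$ if that lift ends at $\vec b$, and to zero otherwise. Every path in $U$ from $\vec a$ to $\vec b$ is homotopic to such a lift. So the image is $A_{\vec a,\vec b}(V)$.
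\end{proof}

\begin{lemma}\label{lemma:tensor}
For every $v$ there exist $w_1,w_2$ such that $M_1\otimes M_2$ and $M_1\oplus M_2$ lie in $\Scal_v$ whenever $M_i\in\Scal_{w_i}$. In particular, tensor products and direct sums of visible objects are visible.
\end{lemma}
\begin{proof}
Choose automorphisms $\iota_1,\iota_2,\iota_3$ of $\PP^1$ which fix $0$ and for which the sets $\iota_i^{-1}\{1,\infty\}$ are disjoint. Let $w$ be given by Lemma \ref{lemma:belyi} for $U=\bigcap_i\iota_i^{-1}X$ and $a=b=0$, and put $w_i=\iota_i(w)$. The loops around the points of $\iota_i^{-1}\{1,\infty\}$ generate the $i$th factor of $\prod_i\pi_1(X,w_i)$ and die in the other two. So $\pi_1(U,w)$ maps onto this product, and for semisimple $V_i$ we get
\begin{equation}\label{eqn:product}
\textstyle\bigotimes_i A_{w_i}(V_i)=A_w\big(\bigotimes_i\iota_i^*V_i\big)\in\Scal_v .
\end{equation}
For $i=1,2$ take $V_i\ne0$ such that $M_i$ is a subquotient of $A_{w_i}(V_i)$. Let $V_3$ be the sum of $\Lambda$ and a nontrivial quadratic character, so that $A_{w_3}(V_3)=\Lambda\oplus\Lambda$. Since each factor contains $\Lambda$, both $M_1\otimes M_2$ and $M_1\oplus M_2$ are subquotients of \eqref{eqn:product}.
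\end{proof}

\begin{lemma}\label{lemma:transport}
Let $V$ be a semisimple local system on a dense open subset of $\PP^1$, let $a,b\in\PP^1$, and let $M_0$ be visible. Suppose that for every tangential base point $\vec a$ at $a$ there is a morphism $M_0\to V_{\vec a}$ whose image generates $V_{\vec a}$ under the monodromy group. Suppose also that $M$ is a subquotient of $V_{\vec b}$ for every tangential base point $\vec b$ at $b$. Then $M$ is visible.
\end{lemma}
\begin{proof}
Given $v$, choose $w_1,w_2$ as in Lemma \ref{lemma:tensor}. By Lemma \ref{lemma:belyi} we have $A_{\vec a,\vec b}(V)\in\Scal_{w_1}$ for suitable $\vec a,\vec b$. The evaluation map $A_{\vec a,\vec b}(V)\otimes M_0\to V_{\vec b}$ is onto. So $V_{\vec b}$, and hence $M$, lies in $\Scal_v$.
\end{proof}

\begin{example}\label{example:tate}
Let $V$ be the first cohomology of the Legendre family $y^2=x(x-1)(x-t)$. It is irreducible. For every tangential base point at $0$, the cohomology of the nodal fiber gives a subobject $\Lambda\subset V_{\vec0}$ with quotient $\Lambda(-1)$. As $\Lambda$ is visible, so is $\Lambda(-1)$. Hence Tate twists of visible objects are visible.
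\end{example}

\begin{lemma}\label{lemma:pure}
Let $E$ be a semisimple local system on $\PP^1\ssm S$ with $S$ finite, and let $\bar E$ be its ordinary (underived) direct image on $\PP^1$. If one stalk of $E$ is visible, then so is $H^1(\PP^1,\bar E)$.
\end{lemma}
\begin{proof}
We may assume that the visible stalk is $E_\infty$ and that $0\in S$. Let $\chi'_t$ be the local system of rank one defined by $\sqrt{1-tx}$. For $t\ne0$ with $1/t\notin S$ put
\[
W_t=H^1\big(\PP^1,\overline{E\otimes\chi'_t}\big).
\]
This defines a local system $W$, which is semisimple by the decomposition theorem. The injectivity argument of Proposition \ref{prop:limit}, applied at $\infty$, gives an embedding $H^1_c(\AA^1,\bar E)\subset W_{\vec0}$ for every $\vec 0$. We also have the exact sequence
\[
E_\infty\to H^1_c(\AA^1,\bar E)\to H^1(\PP^1,\bar E)\to0 .
\]
By Lemma \ref{lemma:transport} it remains to see that the image of $E_\infty$ generates $W$.

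Put $C_t=\PP^1\ssm(S\cup\{1/t,\infty\})$. Then $W_t$ is a quotient of $H^1_c(C_t,E\otimes\chi'_t)$, which Poincar\'e duality identifies with $H_1(C_t,E\otimes\chi'_t)$. If $\Delta\subset\PP^1\ssm S$ is a disk whose interior contains $1/t$ and $\infty$, then $E\otimes\chi'_t$ is trivial on $\partial\Delta$. So we have cycles $\partial\Delta\otimes e$ for $e\in E_\infty$. When $t$ and $\Delta$ are small, these make up the image of $E_\infty$. Any such disk can be shrunk to a small one around $\infty$ while $1/t$ is carried along. So the local subsystem generated by $E_\infty$ contains all these cycles.

Now $\PP^1\ssm S$ retracts onto a graph with two vertices $1/t$ and $\infty$, joined by $|S|$ edges. The monodromy around either vertex is $-1$, so that small circles around them are acyclic. It follows that $H_1(C_t,E\otimes\chi'_t)$ is the direct sum over the edges of a copy of $E_\infty$. If $\Delta$ is a regular neighborhood of an edge, then $\partial\Delta\otimes e$ is $\pm2e$ in the corresponding summand. So these cycles span $W_t$.
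\end{proof}

We say that a local system is \emph{admissible} if its stalks at closed points are visible and its pullback along every morphism from a smooth variety is semisimple. The constant local system is admissible. Admissibility is preserved by pullbacks, duals and tensor products, the last by Chevalley's theorem that tensor products of semisimple representations in characteristic zero are semisimple.

\begin{proposition}\label{prop:visible}
If $L$ is an admissible local system on $Y\ssm Z$, then $H^n(Y,Z;L)$ is visible for all $n$.
\end{proposition}
\begin{proof}
We use induction on $n$, for all $(Y,Z,L)$ at once. The group $H^0$ embeds in a finite sum of stalks, so let $n\ge1$. By Lemma \ref{lemma:pencil} it suffices to show that $\omega(F)$ is visible for $F$ as in Proposition \ref{prop:omega}.

By that proposition, the induction hypothesis and Example \ref{example:tate}, the general stalk of $E$ and all stalks of $F''$ are visible. Let $V$ be the local system on $U$ attached to $F$ in Section \ref{sect:degeneration}, and fix $t\in U$. Then
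\[
\textstyle V_t\cong H^1\big(\PP^1,\overline{E\otimes\chi_t}\big)\oplus\bigoplus_c F''_c ,
\]
which is visible by Lemma \ref{lemma:pure}. By Proposition \ref{prop:limit}, we may apply Lemma \ref{lemma:transport} with $a=t$, $b=0$, $M_0=V_t$ and $M=\omega(F)$.
\end{proof}

To finish we must undo the field extensions. Here we use two ingredients of \cite{petrov}: the cubic map of Lemma 4.2 there, and Proposition 1.1 there. The latter states that every Galois representation over $\QQ$ with finite image embeds in the locally constant functions on the geometric \'etale fundamental group of $X$ at a $k$-rational tangential base point at $0$.

\begin{lemma}\label{lemma:descent}
Let $M\in\Mcal(k)$ be visible and let $v$ be defined over $k$. Then $M$ is a subquotient in $\Mcal(k)$ of $A_v(V)$ for a semisimple $V$ defined over $k$.
\end{lemma}
\begin{proof}
The map $\beta(z)=\frac{27}{4}z(z-1)^2$ is unramified over $X$ and at $0$, and $\beta^{-1}X=\PP^1\ssm\{0,\frac13,1,\frac43,\infty\}$. So $v$ lifts to a tangential base point $w$ at $0$ defined over $k$. Let $\iota_1$ be the identity and let $\iota_2$ be the automorphism which sends $(0,\frac13,\frac43)$ to $(0,1,\infty)$. Put $w_i=\iota_i(w)$. The proofs of Lemmas \ref{lemma:belyi} and \ref{lemma:tensor} now need no field extension. They show that for semisimple $V_1,V_2$ over $k$, the object $A_{w_1}(V_1)\otimes A_{w_2}(V_2)$ is a quotient of some $A_v(V)$ over $k$.

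Over a finite extension $k'$ of $k$, the object $M$ is a subquotient of some $A_{w_1}(V')$. Let $V_1$ be the direct image of $V'$ under $X_{k'}\to X_k$. Over $k'$ it has $V'$ as a summand, so that $A_{w_1}(V_1)$ maps onto $A_{w_1}(V')$. By induction from $k'$ to $k$, the object $M\subset M\otimes R$ is a subquotient of $A_{w_1}(V_1)\otimes R$, where $R=H^0(\operatorname{Spec}k';\Lambda)\in\Mcal(k)$.

By Petrov's proposition, $R$ embeds in the group algebra of a finite Galois equivariant quotient of the geometric fundamental group of $(X,w_2)$. This algebra is $A_{w_2}(V_2)$, where $V_2$ is the permutation local system of the corresponding cover. As these are Artin objects, the statement holds in both settings. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:visible} and Example \ref{example:tate}, the object $H^n(Y,Z;\Lambda)(m)$ is visible. Now apply Lemma \ref{lemma:descent}.
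\end{proof}

\section{The unipotent radical}\label{sect:radical}
In this section we are in the $\ell$-adic setting. Here $A_v(V)$ is a Galois representation for every local system $V$, since it is an equivariant quotient of the group ring of the geometric \'etale fundamental group.

\begin{proposition}\label{prop:radical}
For every local system $V$ on $X$, semisimple or not, and every $v$, the representation $A_v(V)$ is visible.
\end{proposition}

The proof needs a slight extension of Proposition \ref{prop:visible}. Start with an admissible local system on a smooth variety $Y_0$. Extend it along a chain of open embeddings $Y_0\subset\cdots\subset Y_r$, using $!$ or $*$ at each step, and take the direct image under a projective morphism $Y_r\to S$. We call a finite direct sum of shifts of such complexes on $S$ \emph{elementary}.

\begin{lemma}\label{lemma:elementary}
Elementary complexes are stable under smooth pullback, under tensor product with an admissible local system, and under $g_*$ and $g_!$ for every morphism $g$. The cohomology of an elementary complex on a point is visible.
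\end{lemma}
\begin{proof}
The first two assertions follow from base change and the projection formula. For the third it suffices to treat an open embedding $S\subset S'$. We then extend $Y_r\to S$ to a projective morphism $Y_{r+1}\to S'$ and prolong the chain by one step.

Let $S$ be a point. We may replace $Y_r$ by a resolution of the closure of $Y_0$ which is an isomorphism over $Y_0$. So we may assume that each $Y_r\ssm Y_i$ is a union of components of a simple normal crossing divisor. Since $!$ and $*$ along distinct components commute, we may do all the extensions by zero first. The cohomology is then of the form $H^\bullet(Y,Z;L)$, and Proposition \ref{prop:visible} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:radical}]
Fix $x\in X(k)$ and put $X'=X\ssm\{x\}$. For a local system $W$ on $X'$, let $\Bsf W$ be the local system on $X'$ with stalks
\[
(\Bsf W)_y=H^1(X,\{x,y\};W).
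\]
The cohomology in the other degrees vanishes. So $\Bsf$ is exact, and by Lemma \ref{lemma:elementary} it takes elementary local systems to elementary ones. It is also defined for topological local systems. This functor is a version with coefficients of the inductive step in Beilinson's theorem (compare the projection onto the last factor in \cite{looijenga}, proof of Thm.\ 1.1).
\vskip2mm

\emph{Step 1: Topologically, $V|X'$ is a subquotient of an elementary local system.}

Let $V^{ss}$ be the graded of $V$ for the socle filtration of its geometric monodromy, and let $E$ be the local system on $X$ with stalks $E_y=A_{x,y}(V^{ss})$. Its stalks are visible by Lemma \ref{lemma:belyi}. It is semisimple. So is its pullback to any smooth connected variety, for a nonconstant map from such a variety to $X$ has an image of finite index on fundamental groups. Thus $E$ is admissible. Topologically, it contains every simple constituent of $V$.

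Let $\mathcal G$ be the class of topological local systems on $X$ whose restriction to $X'$ is a subquotient of an elementary local system. It is stable under sums, subquotients, and tensor products with the simple constituents of $V$ and their duals. We claim that if
\[
0\to W'\to W''\to\Lambda\to0
\]
is exact on $X$ and $W'\in\mathcal G$, then $W''\in\mathcal G$.

Choose $e\in W''_x$ over $1$. If $s\in W''_y$ lies over $c\in\Lambda$, then $(ce,s)\in W''_x\oplus W''_y$ defines a class in $(\Bsf W'')_y$. Its image in $(\Bsf\Lambda)_y$ is zero, so that it lies in $(\Bsf W')_y$. We thus get a map $W''\to\Bsf W'$ on $X'$. It is injective on $W'$, because a section over $X$ which vanishes at $x$ is zero. Hence $W''$ embeds in $\Bsf W'\oplus\Lambda$, and the claim follows from the exactness of $\Bsf$.

Now let $V_1\subset V_2$ be consecutive terms of a topological composition series of $V$, with quotient $Q$, and assume that $V_1\in\mathcal G$. The preimage $W''$ of $\Lambda\subset Q\otimes Q^\vee$ in $V_2\otimes Q^\vee$ is an extension of $\Lambda$ by $V_1\otimes Q^\vee$, and so lies in $\mathcal G$. As $W''\otimes Q$ maps onto $V_2$, we get $V_2\in\mathcal G$. By induction $V\in\mathcal G$.
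\vskip2mm

\emph{Step 2: If $W$ is an elementary local system on $X'$, then $W_v$ is visible.}

Let $K_1$ be the Kummer local system on $\Gm$, with stalk $H^1(\Gm,\{1,y\})$ at $y\ne1$. Let $K$ be the tensor product of $K_1^{\otimes r}$ with the direct image of $\Lambda$ under $z\mapsto z^N$. The last factor is admissible, and tensoring with $K_1$ is, up to a shift, a composite of a smooth pullback, an extension by zero and a direct image. So $W\otimes K$ is elementary. The fiber $K_v$ is an ordinary stalk of $K$, namely at the tangent vector defined by $v$, and so it is visible.

Let $\tau$ be the local monodromy at $0$. By Grothendieck's local monodromy theorem we can choose $N$ and $r$ such that $(\tau^N-1)^{r+1}$ kills $W_v$. As a $\Lambda[\tau]$-module, $K_v^\vee$ has $\Lambda[\tau]/(\tau^N-1)^{r+1}$ as a summand. Hence the evaluation map
\[
(W\otimes K)_v^{\tau}\otimes K_v^\vee\to W_v
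\]
is onto. The first factor is the stalk at $0$ of the ordinary direct image of $W\otimes K$ on $X'\cup\{0\}$. That sheaf has no sections with compact support, so this stalk embeds in $H^1_c(X',W\otimes K)$. The latter is visible by Lemma \ref{lemma:elementary}, and hence so is $W_v$.
\vskip2mm

\emph{Step 3: Conclusion.}

Let $W$ be an elementary local system as found in Step 1. An element of the group ring of $(X',v)$ which kills $W_v$ also kills $V_v$. So $A_v(V)$ is a Galois equivariant quotient of $A_v(W)\subset W_v\otimes W_v^\vee$, and this is visible by Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
If $V$ is semisimple, then $A_v(V)\cong A_v(V)^\vee$ is a space of matrix coefficients contained in $\Ocal_v^{\rm red}$. So (iii) implies (ii), which implies (i). The ring $\Ocal_v^{\rm alg}$ is the directed union of the $A_v(V)^\vee$, where $V$ runs over all local systems on $X$ defined over $k$ (\cite{petrov}, Lemma 2.8). So if (i) holds for one $v$, then $M$ is visible by Proposition \ref{prop:radical}. By Lemma \ref{lemma:descent}, (iii) then holds for every $v$.
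\end{proof}

\begin{remark}
By Theorem \ref{thm:main}, the class described in Theorem \ref{thm:equal} contains all representations of geometric origin. We do not prove that it contains no others; for irreducible representations that is Conjecture 1.3 of \cite{petrov}, a consequence of the Fontaine--Mazur conjecture. Nor do we know whether $X$ can be replaced by an arbitrary affine hyperbolic curve, since Lemma \ref{lemma:belyi} is special to $X$.
\end{remark}

\end{document}
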